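\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
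\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Near-group categories and Stark's conjecture]{Near-group fusion categories and Stark's conjecture for real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Haagerup subfactor, the Asaeda--Haagerup subfactor and the near-group subfactors can all be built from solutions of polynomial equations attached to a finite abelian group. Radchenko and Wheeler recently solved the near-group equations for infinitely many groups, using exponentials of derivatives of partial zeta functions of real quadratic fields. We determine the Galois action on these exponentials. In doing so we prove the rank one abelian Stark conjecture at a real place of any real quadratic field: Stark's numbers are units in the predicted class fields, they obey the predicted reciprocity law, and their square roots generate abelian extensions. The main step is an integrality theorem for the associator of a near-group category, which yields an analogue of Kronecker's congruence. It follows that the structure constants of these categories generate the maximal abelian extension of each real quadratic field, and that each of the categories has a Galois conjugate coming from a subfactor.
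\end{abstract}

\maketitle

\section{Introduction}

An exotic subfactor usually arrives together with a list of unfamiliar algebraic numbers. Grossman, Izumi and Snyder \cite{GIS} obtained the Asaeda--Haagerup subfactor from a solution of Izumi's equations for $\Z/4\Z\times\Z/2\Z$, written in nested radicals over $\Q(\sqrt{17})$. The Haagerup subfactor involves similar radicals over $\Q(\sqrt{13})$, and no change of gauge makes them cyclotomic \cite{MS}. For finite groups and quantum groups the corresponding numbers are built from roots of unity, and the Galois action on them is explicit. In particular one can tell which Galois conjugates of a given category are unitary. One would like to understand the exotic examples equally well.

The basic family is formed by the near-group categories \cite{Izu01,EG}. Their simple objects are the elements of an abelian group $G$ of order $n$ and one more object $\rho$, with
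\begin{equation}\label{fusion}
g\otimes\rho\cong\rho\otimes g\cong\rho,\qquad \rho\otimes\rho\cong n\rho\oplus\bigoplus_{g\in G}g .
\end{equation}
The generalized Haagerup categories of odd order are de-equivariantizations of such categories \cite{Izu17,GSY}. For a long time only finitely many examples were known. This year Huang \cite{Hua}, Gannon--Schopieray--Yadav \cite{GSY} and Radchenko--Wheeler \cite{RW} constructed infinite families from the double sine function; see also \cite{HLLPR}. The solutions they write down are not unitary, so to get subfactors from them one has to know their Galois conjugates.

The same question is a well-known problem in number theory. By a formula of Shintani \cite{Shi77}, the solutions in \cite{RW} are essentially the numbers which Stark \cite{Sta76,Sta80} conjectured to be units in class fields of real quadratic fields. Shintani proved parts of the conjecture in special cases \cite{Shi78}, and Dasgupta and Kakde generated these class fields by $p$-adic means \cite{DK}. Radchenko and Wheeler proved that Stark's numbers are algebraic, and are units at the primes above $2$. Their identities left the Galois action undetermined, as is emphasized in \cite{AFK}.

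Our goal is to determine it. Let $K\subset\R$ be a real quadratic field and let $H$ be a finite abelian extension of $K$. Let $S$ be a finite set of primes of $K$ containing those which ramify in $H$. For $\sigma\in\Gal(H/K)$ put $\zeta_S(s,\sigma)=\sum N(\fa)^{-s}$, summed over the integral ideals prime to $S$ with Artin symbol $\sigma$.

\begin{theorem}\label{main}
Suppose that $H\subset\R$ and that $S$ is non-empty. Then $\varepsilon_S=\exp(-2\zeta_S'(0,1))$ is a unit of $H$, we have
$$\sigma(\varepsilon_S)=\exp(-2\zeta_S'(0,\sigma))\quad\text{for all }\sigma\in\Gal(H/K),$$
and $H(\sqrt{\varepsilon_S})$ is abelian over $K$.
\end{theorem}

This is the rank one abelian Stark conjecture at a real place of $K$, in the strong form of \cite{Sta80} and \cite[Chapter IV]{Tat}. (If $S$ is empty then both real places split in $H$, and the conjecture is elementary.) As a consequence, the structure constants of near-group categories generate the maximal abelian extension of $K$. They are special values of a meromorphic function, so this answers Hilbert's twelfth problem for real quadratic fields in the way proposed by Stark and Shintani. The theorem also identifies unitary Galois conjugates of all the categories of \cite{RW}.

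Here is the idea of the proof. Let $E:G\to\C$ be one of the solutions of \cite{RW}, and let $\fP$ be a prime above an odd prime $p$ dividing $n$. We show that $E$ is periodic modulo $\fP$ under some subgroup of order $p$. This subgroup plays the role of the kernel of Frobenius on an elliptic curve with complex multiplication. The product of $E$ over one of its cosets is then congruent to a $p$th power. On the other hand, by additivity of zeta functions the same product is a value of a second solution. Comparing the two gives a congruence of Kronecker's type, and the Chebotarev density theorem turns it into a reciprocity law.

The periodicity is where the categories are needed. It follows once we know that every complete contraction of the associator of $\rho$ is integral at $\fP$. We express such contractions as invariants of ribbon graphs in the Drinfeld center, and then as invariants of links in a permutation gauging. Finally we prove that these link invariants are algebraic integers, using harmonic maps to buildings.

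Several ingredients have precedents. The passage from congruences to reciprocity is modeled on the classical theory of complex multiplication, and a Frobenius identity for Haagerup--Izumi categories in characteristic $2$ appears in \cite{GSY}. Proving integrality by harmonic maps goes back to Gromov and Schoen \cite{GS}, and Godfard \cite{God} has applied the archimedean counterpart of this theory to braided fusion categories. The relation between permutation defects and handles is familiar from \cite{BS}.

The paper is organized as follows. Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:braided} we prove the integrality statements for braided categories, and in Section \ref{sec:reduction} we apply them to near-group categories. In Section \ref{sec:reciprocity} we prove Theorem \ref{main}. Section \ref{sec:apps} gives the applications to class fields and to subfactors.

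\section{Preliminaries}\label{sec:prelim}

We use \cite{EGNO} as our reference for fusion categories. We regard $\overline{\Q}$ as a subfield of $\C$, and the letter $\fP$ always denotes a maximal ideal in its ring of integers. We fix a real quadratic field $K\subset\R$ and write $\beta\mapsto\beta'$ for its non-trivial automorphism. The other real place of $K$ is called $\infty_2$.

\subsection{Finite quantum dilogarithms and near-group categories}

For $\gamma\in SL_2(\Z)$ with bottom row $(r,s)$, the modular quantum dilogarithm is
$$\Phi_{\gamma,k,l}(z;t)=\frac{(q^ke^{2\pi iz};q)_\infty}{(\tilde q^{\,l}e^{2\pi iz/(rt+s)};\tilde q)_\infty},\qquad q=e^{2\pi it},\quad \tilde q=e^{2\pi i\gamma t}.$$
It continues meromorphically to real $t$ with $rt+s>0$, and its zeros and poles lie in $\Z t+\Z$ \cite[\S2.2]{RW}.

Let $L\subset K$ be a lattice and let $\epsilon>1$ be a totally positive unit with $\epsilon L=L$. The group
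$$G=(\epsilon-1)^{-1}L/L$$
has order $n=\epsilon+\epsilon^{-1}-2$. After rescaling by a totally positive number, chosen once for each $L$, we may assume that $L=\Z\omega+\Z$ with $0<\omega'<1<\omega$. Let $\gamma$ be the matrix with $\gamma\binom{\omega}{1}=\epsilon\binom{\omega}{1}$. We write $[v]$ for the coefficient of $\omega$ in $v\in L$, and we omit the argument $t=\omega$ from $\Phi$.

\begin{definition}\cite{RW}
The function $E=E_{L,\epsilon}:G\to\C^\times$ is given by $E(0)=\sqrt\epsilon$ and
$$E(x)=\mu_\gamma\,\Phi_{\gamma,[x/\epsilon-x],0}(x)\qquad(x\neq0),$$
where the root of unity $\mu_\gamma$ is the multiplier of the Dedekind eta function.
\end{definition}

The next theorem combines \cite[Theorems 1 and 2]{RW} with Izumi's construction \cite[\S5]{Izu01}, applied to $b=E/\sqrt n$. Radchenko and Wheeler show that this construction does not require Izumi's unitarity condition.

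\begin{theorem}\cite{Izu01,RW}\label{rw}
The function $E$ is well defined and has algebraic values. There is an even function $a$ on $G$, with values in roots of unity, such that $\langle x,y\rangle=a(x)a(y)/a(x+y)$ is a non-degenerate bicharacter and
\begin{equation}\label{reflection}
a(x)E(x)E(-x)=1\qquad(x\neq0).
\end{equation}
There is a fusion category $\cC=\cC_{L,\epsilon}$ with fusion rules \eqref{fusion}, and a basis $\{T_g\}_{g\in G}$ of $V=\Hom(\rho,\rho\otimes\rho)$, such that
\begin{equation}\label{assoc}
(1_\rho\otimes T_g)T_k=\frac1{\sqrt n}\sum_{h\in G}a(h)E(g+h)\langle k,g\rangle\,(T_{h+k}\otimes1_\rho)T_{-h}+\cdots.
\end{equation}
The omitted terms are those in which the first two factors of $\rho^{\otimes3}$ fuse to an invertible object.
\end{theorem}

We need two elementary symmetries of $E$.

\begin{lemma}\label{sym}
\begin{enumerate}
\item For $x\neq0$ we have $|E(x)|^2=E(x)/E(-x)=a(x)E(x)^2$. In particular $E(x)/|E(x)|$ is a root of unity.
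\item For every $k\geq1$, the function $E_{L,\epsilon^k}$ is invariant under $x\mapsto\epsilon x$.
\end{enumerate}
\end{lemma}

\begin{proof}
All identities for $\Phi$ used here follow from the definition and \cite[\S2.2]{RW}.

(1) For real arguments we have $\overline{\Phi_{\gamma,m,l}(z)}=\Phi_{\gamma,1-m,1-l}(-z)^{-1}$. At the points defining $E$ the value of $\Phi$ is unchanged when both indices are shifted by $1$. Hence $\overline{E(x)}=E(-x)^{-1}$, and we apply \eqref{reflection}.

(2) Let $x\notin L$ and suppose that $v=\epsilon^{-k}x-x\in L$. The cocycle relation computes $\Phi_{\gamma^{k+1},[v],0}(x)$ in two ways:
$$\Phi_{\gamma,0,0}(x+v)\,\Phi_{\gamma^k,[v],0}(x)=\Phi_{\gamma^k,[v/\epsilon],0}(x/\epsilon)\,\Phi_{\gamma,[v],[v/\epsilon]}(x).$$
The two factors involving $\Phi_\gamma$ are equal by the translation rule, and they are finite and non-zero. Cancelling them gives the claim.
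\end{proof}

\subsection{Partial zeta functions}

By a \emph{coset} we mean a set $C=x+L$, where $L\subset K$ is a lattice and $x\in K\setminus L$. For a totally positive unit $\epsilon>1$ with $\epsilon C=C$, let $Z_\epsilon(s,C)$ be the continuation of
$$\sum_{\beta\in C/\epsilon^{\Z}}\sgn(\beta')\,|\beta\beta'|^{-s}.$$

\begin{theorem}\cite{Shi77,Yam}\label{shintani}
We have $Z_\epsilon(0,C)=0$ and $\log|E_{L,\epsilon}(x)|=-\frac12Z_\epsilon'(0,C)$.
\end{theorem}

For fractional ideals $L$ and the smallest possible $\epsilon$, this form of Shintani's formula is in \cite[\S2.3]{RW}. Replacing $\epsilon$ by $\epsilon^k$ multiplies both sides by $k$. For arbitrary lattices see \cite[Theorem 1.1]{Kop}; Theorem \ref{main} only uses fractional ideals.

Put $\lambda(C)=-Z'_\epsilon(0,C)/(2\log\epsilon)$. This number does not depend on $\epsilon$, and it is additive over finite disjoint unions of cosets. Moreover
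\begin{equation}\label{lambda}
|E_{L,\epsilon}(x)|=\epsilon^{\lambda(C)},\qquad\lambda(\beta C)=\sgn(\beta')\lambda(C)\quad(\beta\in K^\times).
\end{equation}

Let $\ff\neq(1)$ be a non-zero integral ideal and let $\Cl_\ff$ be the ray class group modulo $\ff\infty_2$. For $\fc\in\Cl_\ff$ with partial zeta function $\zeta(s,\fc)$, set
$$\xi(\fc)=\exp(-\zeta'(0,\fc)).$$
Let $\fr\in\Cl_\ff$ be the class of $(\beta)$, where $\beta\equiv1\pmod\ff$ and $\beta'<0$. The $L$-function modulo $\ff$ of a character trivial on $\fr$ vanishes to order at least two at $s=0$. Therefore
\begin{equation}\label{inverse}
\xi(\fc\fr)=\xi(\fc)^{-1}.
\end{equation}

The units $\eta\equiv1\pmod\ff$ with $\eta'>0$ form an infinite cyclic group. Let $\eta=\eta_\ff$ be its generator with $|\eta|>1$; it may be negative. Take an integral ideal $\fa\in\fc$ and let $C=1+\ff\fa^{-1}$. The map $\beta\mapsto\beta\fa$ identifies the elements of $C/\eta^\Z$ having $\beta'>0$ with the integral ideals in $\fc$, and those having $\beta'<0$ with the integral ideals in $\fc\fr$. Together with \eqref{inverse} this gives
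\begin{equation}\label{xi}
\xi(\fc)=|\eta|^{\lambda(1+\ff\fa^{-1})}.
\end{equation}

\subsection{The Drinfeld center}

Let $\cC$ be a spherical fusion category, let $F:Z(\cC)\to\cC$ be the forgetful functor, and let $I$ be its adjoint. Then $FI(Y)\cong\bigoplus_U U\otimes Y\otimes U^*$, summed over the simple objects $U$, and $\End(I(Y))$ is the tube algebra $\bigoplus_U\Hom(U\otimes Y,Y\otimes U)$. The object $I(\one)$ is a connected commutative Frobenius algebra with trivial twist. Its category of modules is equivalent to $\cC$, and $F$ corresponds to the free module functor \cite{DMNO}.

\begin{theorem}\cite[Theorem 2.13]{Ost}\label{ostrik}
Suppose that the fusion ring of $\cC$ is commutative. Then $I(\one)$ is a sum of distinct simple objects $W_\psi$ indexed by the characters $\psi$ of this ring, where $\psi$ gives the action by encircling on $\Hom(\one,F(W_\psi))$. Moreover
$$\dim W_\psi=\frac{\dim\cC}{\sum_U\psi(U)\psi(U^*)}.$$
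\end{theorem}

\subsection{Symmetric differentials of $p$-adic local systems}

Let $\Bbbk$ be a finite extension of $\Q_p$. A semisimple $\Bbbk$-local system of rank $r$ on a smooth complex projective variety admits an equivariant pluriharmonic map to the space of norms on $\Bbbk^r$. Near a generic point this map takes values in an apartment $\R^r$. The $(1,0)$-parts of the differentials of its coordinates are then holomorphic one-forms, well defined up to order, and their power sums extend over the whole variety. For a general local system one uses the semisimplification.

The construction is due to Gromov--Schoen \cite{GS} and Katzarkov \cite{Kat}. For its functoriality and its independence of the chosen map, see \cite[\S3]{Eys}, \cite{DM} and \cite{BBT}; pullbacks of semisimple local systems are semisimple by \cite{Cor}. We use the following properties.

\begin{theorem}\label{forms}
A $\Bbbk$-local system $\V$ of rank $r$ on a smooth connected projective variety $Y$ determines sections $Q_j(\V)\in H^0(Y,S^j\Omega^1_Y)$ for $j\geq1$. At every point they are the power sums of $r$ cotangent vectors. They satisfy:
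\begin{enumerate}
\item $Q_j(\V\oplus\V')=Q_j(\V)+Q_j(\V')$;
\item $Q_j(f^*\V)=f^*Q_j(\V)$ for every morphism $f$ of such varieties;
\item if all $Q_j(\V)$ vanish, then all eigenvalues of the monodromy of $\V$ are $p$-adic integers.
\end{enumerate}
\end{theorem}

Now let $\V$ be a local system on a smooth quasi-projective variety $U$. Suppose that it has finite monodromy around every puncture of every algebraic curve mapping to $U$. By Selberg's lemma there is a finite Galois \'etale cover $U'\to U$ over which the monodromy group is torsion-free. The pullback of $\V$ therefore extends over any smooth projective compactification of $U'$. By (2), the resulting differentials do not depend on the choices, and they descend to $U$. We again call them $Q_j(\V)$. Passing to common covers and compactifications shows that they satisfy (1)--(3).

\section{Integrality in braided fusion categories}\label{sec:braided}

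In this section we prove that certain sums of ribbon graph invariants are algebraic integers. The first step is to treat braids.

\subsection{Eigenvalues of braids}

\begin{lemma}\label{braid}
Let $\cB$ be a ribbon fusion category. If a braid colored by objects of $\cB$ defines an endomorphism, then its eigenvalues are algebraic integers.
\end{lemma}

\begin{proof}
Replacing the braid by a power, we may assume that it is pure. Fix a prime $p$ and an isomorphism $\C\cong\overline\Q_p$. It is enough to show that the eigenvalues are $p$-adic integers for every such choice. The finitely many structure constants of $\cB$ lie in a finite extension $\Bbbk$ of $\Q_p$.

Let $U_m$ be the space of tuples $(z_0,\dots,z_m)$ of distinct complex numbers. The braiding defines a $\Bbbk$-local system $\V(Y;X_0,\dots,X_m)$ on $U_m$ with fiber $\Hom(Y,X_0\otimes\dots\otimes X_m)$. The monodromy around a puncture of a curve in $U_m$ is a product of powers of commuting full twists, one for each cluster of points. Each full twist has finite order by Vafa's theorem \cite{Vaf}. So the differentials $Q_j$ are defined.

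Fix $Y$, $X_0$ and $j\geq1$. For a simple object $X$ put $c_X=\FPdim X/\FPdim\cB$. Then $\sum_Xc_X[X]$ is an idempotent in the real fusion algebra. Define a holomorphic function on $U_m$ by
$$f_m=\sum_{X_1,\dots,X_m}c_{X_1}\cdots c_{X_m}\,Q_j\bigl(\V(Y;X_0,X_1,\dots,X_m)\bigr)(\partial/\partial z_0),$$
where the sum is over simple objects. By Theorem \ref{forms}(2), it is symmetric in $z_1,\dots,z_m$, invariant under translation, and homogeneous of degree $-j$.

We claim that $f_m$ extends holomorphically across the divisors $z_i=\infty$ and $z_i=z_k$ for $i,k\geq1$. Add the open stratum $B$ of such a divisor to $U_m$, and normalize in the cover used to define $Q_j$. The normalization is smooth, and the local system extends over it. The vector field $\partial/\partial z_0$ is tangent to $B$, so it lifts to a holomorphic vector field. This proves the claim.

Now let $B\cong U_{m-1}$ be the stratum $z_{m-1}=z_m$. A punctured neighborhood of $B$ has fundamental group $\pi_1(B)\times\Z$, and the first factor acts through $\V(Y;X_0,\dots,X_{m-1}\otimes X_m)$. So on a finite cover of $B$ this local system agrees with the restriction of the extended one. Theorem \ref{forms}(1) and (2), together with the idempotent property, give
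\begin{equation}\label{collide}
f_m|_{z_{m-1}=z_m}=f_{m-1}.
\end{equation}

Set $z_0=0$ and $w_i=1/z_i$. Then $f_m$ is holomorphic in $w\in\C^m$ outside a set of codimension two. Hence it is entire, and so it is a symmetric homogeneous polynomial of degree $j$. By \eqref{collide}, its value depends only on the set $\{w_1,\dots,w_m\}$, and not on the multiplicities or on $m$.

Fix $w_1,\dots,w_s$ and take $m>s+j$. Evaluate $f_m$ at the point in which $w_i$ is repeated $k_i$ times and the remaining coordinates are $0$. Writing $f_m$ in terms of power sums shows that the result is a polynomial $P(k_1,\dots,k_s)$ of degree at most $j$, with $P(0)=0$. This polynomial is constant on the integer points with all $k_i\geq1$ and $\sum k_i\leq m-1$. These points determine a polynomial of degree at most $j$, so $P=0$. Taking all $k_i\geq1$ and $\sum k_i=m$, we find that $f_s=0$.

At any point of $U_s$, evaluate the cotangent vectors of Theorem \ref{forms} on $\partial/\partial z_0$, and give the resulting numbers the weights $c_{X_1}\cdots c_{X_s}$. We obtain a finitely supported positive measure on $\C$, and we have just shown that its $j$th moment vanishes for every $j\geq1$. It is therefore supported at $0$. Since $Y$ and $X_0$ were arbitrary, the same conclusion holds for each $\partial/\partial z_i$. Thus all $Q_j$ vanish, and Theorem \ref{forms}(3) applies.
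\end{proof}

\subsection{Pairs of ribbon graphs}

Let $\cM$ be a pseudo-unitary modular category, put $D=\sqrt{\dim\cM}$, and let $X$ be a symmetrically self-dual simple object. Let $\Gamma_1$ and $\Gamma_2$ be closed ribbon graphs with edges colored by $X$, each having $k$ empty coupons and no other vertices. Suppose that the $i$th coupon of $\Gamma_1$ accepts an element of $\Hom(\one,X^{\otimes m_i})$, and that the $i$th coupon of $\Gamma_2$ accepts an element of the dual space $\Hom(X^{\otimes m_i},\one)$. Summing over dual bases, we put
$$\langle\Gamma_1,\Gamma_2\rangle=\sum_{x_1,\dots,x_k}\Gamma_1(x_1,\dots,x_k)\,\Gamma_2(x_1^*,\dots,x_k^*).$$

\begin{lemma}\label{pairs}
The number $D^k\langle\Gamma_1,\Gamma_2\rangle$ is an algebraic integer.
\end{lemma}

\begin{proof}
Write $Y_i=X^{\otimes m_i}$. Pulling the coupons to one side of each diagram gives tangles $R_1:\one\to\bigotimes Y_i$ and $R_2:\bigotimes Y_i\to\one$ with
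$$\langle\Gamma_1,\Gamma_2\rangle=R_2(\Pi_1\otimes\dots\otimes\Pi_k)R_1,$$
where $\Pi_i$ projects onto the part of $Y_i$ which is a multiple of $\one$.

The swap action on $\cM\boxtimes\cM$ extends to a $\Z/2\Z$-crossed braided fusion category $\cE$. Its odd part contains a simple object $J$ with $J\otimes J^*\cong\bigoplus_UU\boxtimes U^*$ \cite{BS,ENO,EJP}. The category $\cE$ is pseudo-unitary, and $\dim J=D$. Let $\cB$ be its equivariantization, which is a ribbon fusion category. Both $\tilde X=(X\boxtimes\one)\oplus(\one\boxtimes X)$ and $J$ lift to $\cB$. For $J$ this holds because its twist identifies it with its image under the involution. We evaluate diagrams in $\cE$, where we also have the two idempotents $e_1,e_2$ of $\tilde X$.

Form the link $R_2R_1$ colored by $\tilde X$, and encircle each bundle of strands $Y_i$ by an unknot colored by $J$. Insert $e_1$ on every component of $R_1$ and $e_2$ on every component of $R_2$. Encircling by $J$ defines a morphism $Y\boxtimes\one\to\one\boxtimes Y$ which is natural in $Y\in\cM$. It vanishes when $Y$ is simple and non-trivial, and it equals $D$ when $Y=\one$. Hence the value of the decorated link is $D^k\langle\Gamma_1,\Gamma_2\rangle$.

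The idempotents slide along the link, except that $e_1$ and $e_2$ are exchanged at one of the two kinds of crossing with $J$. By Alexander's theorem, the value is therefore zero or a root of unity times $\tr(\beta e)$. Here $\beta$ is a colored braid, and $e$ is a tensor product of copies of $e_1$, $e_2$ and $1_J$. Conjugation by $\beta$ permutes the finitely many idempotents of this form, and $\beta$ is integral over $\Z$ by Lemma \ref{braid}. So $\beta$ and these idempotents generate a ring which is finitely generated as an abelian group. Thus $\beta e$ has integral eigenvalues. Its trace is integral because dimensions of objects are algebraic integers.
\end{proof}

\section{Reduction of near-group categories modulo primes}\label{sec:reduction}

Throughout this section $E=E_{L,\epsilon}$ and $\cC=\cC_{L,\epsilon}$. Our aim is the following theorem, which is the only consequence of the categorical arguments that we need later.

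\begin{theorem}\label{periodic}
\begin{enumerate}
\item The values of $E$ are algebraic units.
\item Let $\fP$ lie above an odd prime $p$ dividing $n$. Then there is an element $y\in G$ of order $p$ such that $E(x+y)\equiv E(x)\pmod\fP$ for all $x\in G$.
\end{enumerate}
\end{theorem}

Let $\tau\in\End(V\otimes V)$ be the block of the associator displayed in \eqref{assoc}. A \emph{complete contraction} of $m$ copies of $\tau$ is the trace of $\tau^{\otimes m}$ composed with a permutation of the $2m$ tensor factors. Let $n_2$ be the largest power of $2$ dividing $n$, and put $\kappa=(n+4)n_2$.

\begin{lemma}\label{contraction}
There is an absolute constant $M\in\mathbb N$ such that $\kappa^{Mm}z$ is an algebraic integer for every complete contraction $z$ of $m$ copies of $\tau$.
\end{lemma}

This statement is invariant under Galois conjugation. Some conjugate of $\cC$ is pseudo-unitary \cite[Theorem IV.3.6]{Tho}, and in the next two subsections we replace $\cC$ by it. Then $d=\dim\rho$ is the positive root of $d^2=nd+n$. Note that $d$ is irrational and that $1+d$ is a unit.

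\subsection{The structure of the center}

The fusion ring has two characters which are trivial on $G$. They send $\rho$ to $d$ and to $-n/d$. Its other characters are the non-trivial characters $\chi$ of $G$, extended by $\chi(\rho)=0$. By Theorem \ref{ostrik},
$$I(\one)=\one\oplus X\oplus\bigoplus_{\chi\neq1}W_\chi,\qquad\dim X=1+d,\quad\dim W_\chi=2+d.$$
For every $g\in G$ we also have
\begin{equation}\label{induced}
FI(g)\cong g^{\oplus n}\oplus\bigoplus_{h\in G}h\oplus n\rho .
\end{equation}
Since $d$ is irrational, it follows that $F(X)=\one\oplus\rho$ and $F(W_\chi)=\one\oplus g_\chi\oplus\rho$, where $\chi\mapsto g_\chi$ is a bijection onto $G\setminus\{0\}$.

\begin{lemma}\label{center}
\begin{enumerate}
\item The object $A=\one\oplus X$ is a Frobenius subalgebra of $I(\one)$, and for all $k$ we have
\begin{equation}\label{boxes}
\Hom_\cC(\one,F(X)^{\otimes k})=\Hom_{Z(\cC)}(\one,A\otimes X^{\otimes k}).
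\end{equation}
\item The object $X$ lies in a modular subcategory $\cM\subset Z(\cC)$ with $\dim\cM=\kappa d^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first lift $G$ to the center. The tube algebra $\End(I(g))$ is the sum of a twisted group algebra of $G$ and a line on which that algebra acts. The twisted group algebra is therefore commutative. A semisimple algebra with a commutative subalgebra of codimension one is commutative, so $I(g)$ has $n+1$ simple summands. By \eqref{induced}, there is one of them, $\tilde g$, such that $F(\tilde g)$ does not contain $\rho$. Then $\one$ is the only summand of $I(\one)$ which can occur in $\tilde g\otimes\tilde g^*$. Hence $F(\tilde g)$ is simple, and $F(\tilde g)=g$. As the only lift of $\one$ is $\one$, the objects $\tilde g$ span a pointed subcategory $\cP$ with group $G$.

Restricting to the summand $\one\subset F(W_\psi)$ shows that the double braiding of $\tilde h$ with $W_\psi$ is $\psi(h)$, for a suitable orientation convention. So $A$ is exactly the part of $I(\one)$ which lies in the centralizer of $\cP$. This proves (1).

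The simple objects $W_\chi^*=W_{\bar\chi}$ and $\tilde g_\chi^{-1}\otimes W_\chi$ have the same image $\one\oplus(-g_\chi)\oplus\rho$ in $\cC$. They are both summands of $I(\one)$, so they are isomorphic. Thus the double braiding of $\tilde g_\chi$ with $\cP$ is $\chi^2$. It is trivial only if $W_\chi$ is self-dual, which means that $2g_\chi=0$. Therefore the subcategory of $\cP$ given by the elements of odd order is non-degenerate. Its centralizer $\cM$ is modular and contains $X$, and
$$\dim\cM=\frac{(n+d^2)^2}{n/n_2}=\frac{n(n+4)d^2}{n/n_2}=\kappa d^2.\qedhere$$
\end{proof}

Multiplication in $A$ followed by projection onto $\one$ is a symmetric self-duality of $A$, and hence of $X$. We use it to draw unoriented strands. The components of the multiplication are then identities, a cap, and a single trivalent vertex $v\in\Hom(\one,X^{\otimes3})$.

\begin{lemma}\label{theta}
The space $\Hom(\one,X^{\otimes3})$ is one-dimensional. The theta graph formed from two copies of $v$ has value $d(1+d)$.
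\end{lemma}

\begin{proof}
For $k=2$ the left side of \eqref{boxes} has dimension two, which gives the first claim. Comultiplication followed by multiplication is an $A$-module endomorphism of $A$, hence a scalar. Applying it to the unit shows that this scalar is $\dim A$. So the theta graph of $A$ has value $(2+d)^2$. Expanding its three edges, we find that the theta graph of $v$ has value $(2+d)^2-1-3(1+d)=d(1+d)$.
\end{proof}

\subsection{Contractions of the associator}

\begin{proof}[Proof of Lemma \ref{contraction}]
The spaces $\Hom(\rho,\rho^{\otimes2})$ and $\Hom(\rho^{\otimes2},\rho)$ are dual under composition. This pairing is $d^{-1}$ times a theta graph, and each matrix entry of $\tau$ is $d^{-1}$ times a tetrahedron. Insert a copy of the pairing in the middle of each of the $2m$ contractions in $z$. There are now $k=4m$ sums over dual bases, each joining a vertex of a tetrahedron to a vertex of a theta graph.

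Since $\rho$ is simple, the connected sum of two closed diagrams along edges colored by $\rho$ has value $d^{-1}$ times the product of their values. Let $\Gamma_1$ be a connected sum of the $m$ tetrahedra, and let $\Gamma_2$ be a connected sum of the $2m$ theta graphs. We obtain
\begin{equation}\label{twoballs}
d^2z=d^k\sum_{x_1,\dots,x_k}\Gamma_1(x_1,\dots,x_k)\,\Gamma_2(x_1^*,\dots,x_k^*).
\end{equation}
Here $x_i$ and $x_i^*$ run over bases of $\Hom_\cC(\one,\rho^{\otimes3})$ which are dual for the theta graph pairing itself.

Next we move these diagrams to $\cM$. Let $\pi\in\Hom_\cC(\one,F(X))$ correspond under \eqref{boxes} to the cup $\one\to X\otimes X$. The projection of $F(X)$ onto $\rho$ is $1-(1+d)^{-1}\pi\pi^*$, where $\pi^*$ is the dual morphism. Color every edge by $F(X)$ and insert this projection on it. The sums in \eqref{twoballs} may then be taken over $\Hom_\cC(\one,F(X)^{\otimes3})$.

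Since $F$ is the free module functor, a planar diagram with such boxes is evaluated as follows. We replace each box by the corresponding morphism in \eqref{boxes}, lead all the legs colored by $A$ across the diagram, multiply them together, and project onto $\one$. In particular the theta graph pairing in $\cC$ becomes the pairing in $\cM$ which joins the four legs of two copies of $A\otimes X^{\otimes3}$.

Now expand the projections and every edge colored by $A=\one\oplus X$. As $1+d$ is a unit, $d^2z$ becomes a linear combination, with algebraic integer coefficients, of numbers
$$t=d^k\langle\Gamma_1',\Gamma_2'\rangle.$$
The graphs $\Gamma_i'$ are as in Lemma \ref{pairs}, except that between them they contain $l$ copies of $v$, where $l$ is at most an absolute constant times $m$.

To remove these vertices, write
$$t^2=d^{2k}\langle\Gamma_1'\sqcup\Gamma_2',\,\Gamma_2'\sqcup\Gamma_1'\rangle.$$
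Each side now contains $l$ copies of $v$, and we match them in pairs. By Lemma \ref{theta}, each pair equals $d(1+d)$ times a pair of empty coupons summed over dual bases. Thus $t^2$ is a unit times $d^{2k+l}\langle\Gamma_1'',\Gamma_2''\rangle$, for graphs with $2k+l$ coupons and no other vertices. Since $D=\sqrt\kappa\,d$, Lemma \ref{pairs} shows that $\kappa^{k+l/2}t^2$ is an algebraic integer.

We conclude that $d^2\kappa^{Mm}z$ is an algebraic integer for some absolute constant $M$. For every $r$, the power $z^r$ is a complete contraction of $rm$ copies of $\tau$. So $d^2(\kappa^{Mm}z)^r$ is integral for all $r$, which forces $\kappa^{Mm}z$ to be integral.
\end{proof}

\subsection{Units and periods}

We return to the original function $E$. Identify $\sum f(g)T_g\in V$ with the function $f$ on $G$. Put
$$\int f=\frac1{\sqrt n}\sum_{g\in G}f(g),\qquad\delta=\sqrt n\,1_{\{0\}},\qquad\tilde E(x)=a(x)E(-x).$$
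Then \eqref{assoc} reads
\begin{equation}\label{kernel}
\tau(f_1\otimes f_2)(x,y)=a(y)f_2(x+y)\int E(g-y)\langle x+y,g\rangle f_1(g)\,dg.
\end{equation}
Contract the first output of $\tau$ with its second input, or the second output with the first input. Using $\langle x,x\rangle=a(x)^{-2}$, we get $\sqrt\epsilon$ times the operators
\begin{equation}\label{rankone}
f\mapsto f(0)\,\delta\qquad\text{and}\qquad f\mapsto\Bigl(\int f/a\Bigr)a,
\end{equation}
respectively. We also have
\begin{equation}\label{coproduct}
\tau(\delta\otimes f)(x,y)=\tilde E(y)f(x+y).
\end{equation}
We will use the standard fact that if the traces of all powers of an operator are integral at $\fP$, then so are its eigenvalues.

\begin{proof}[Proof of Theorem \ref{periodic}]
(1) Set $x=0$ in \eqref{coproduct} and use \eqref{rankone}. This shows that multiplication by $\sqrt\epsilon\,\tilde E$ is a contraction of two copies of $\tau$. By Lemma \ref{contraction}, the numbers $\kappa^{2M}E(x)$ are algebraic integers.

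Fix $x\neq0$ and any prime $\fP$, and apply this to $\epsilon^k$ for a large prime number $k$. By \eqref{lambda} and Lemma \ref{sym}(1), $E_{L,\epsilon^k}(x)$ is a root of unity times $E(x)^k$. The corresponding $\kappa$ divides $(\epsilon^k-\epsilon^{-k})^2$. The valuation of this number at $\fP$ does not depend on $k$, because $(\epsilon^{2k}-1)/(\epsilon^2-1)$ is prime to $\fP$. Letting $k\to\infty$ shows that $E(x)$ is integral at $\fP$. By \eqref{reflection} it is a unit, and so is $E(0)=\sqrt\epsilon$.

(2) Now $\kappa$ is prime to $\fP$. Let $O\subset\overline\Q$ be the valuation ring of $\fP$. Call a mixed tensor on $V$ \emph{admissible} if it is an $O$-linear combination of contractions of copies of
$$\tau,\qquad\delta,\qquad a,\qquad f\mapsto f(0),\qquad f\mapsto\int f/a.$$
In a complete contraction there are as many of the two vectors as of the two functionals, so they can be paired into operators of rank one. Each of these is one of the operators \eqref{rankone} or a product of the two. By Lemma \ref{contraction}, admissible scalars lie in $O$. Consequently an admissible operator has eigenvalues in $O$. If its determinant is a unit, then its inverse is admissible by the Cayley--Hamilton theorem.

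Multiplication by $\tilde E$ is admissible, and by (1) so is its inverse. By \eqref{coproduct}, the map $\Delta f(x,y)=f(x+y)$ is admissible. The operator
$$\Theta f(x)=\tau(f\otimes a)(x,0)=a(x)\int E(g)\langle x,g\rangle f(g)\,dg$$
is admissible too. Its determinant is a unit, since the Fourier transform has finite order. By \eqref{kernel} we have $\tau(\Theta^{-1}f_1\otimes f_2)(x,0)=f_1(x)f_2(x)/a(x)$, so this product is admissible.

It follows that if $\Psi\in V^{\otimes r}$ is admissible, then so is multiplication by the function $\Psi/a^{\otimes r}$ on $G^r$. Therefore all values of $\Psi$ lie in $O$. This means that we may add all the functionals $f\mapsto f(h)$ to our list, and admissible scalars will still lie in $O$. Combining these functionals with $\Delta$ makes all translations admissible.

Let $R$ be the $O$-algebra of functions generated by the translates of $\tilde E$. Multiplication by any $f\in R$ is now admissible. Applying it to $a$, and then applying the last functional in the list, gives $\int f\in O$. As $p$ divides $n$, we obtain
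\begin{equation}\label{sumzero}
\sum_{x\in G}f(x)\equiv0\pmod\fP\qquad\text{for all }f\in R.
\end{equation}

Let $G_0\subset G$ be the group of periods of $\tilde E$ modulo $\fP$. Modulo $\fP$, the translates of $\tilde E$ separate the cosets of $G_0$. So some $f\in R$ is congruent to the characteristic function of $G_0$. By \eqref{sumzero}, $p$ divides $|G_0|$, and $G_0$ contains an element $y$ of order $p$. Finally, $a(x+y)/a(x)$ is a root of unity of $p$-power order, so it is congruent to $1$. Hence $y$ is also a period of $E$ modulo $\fP$.
\end{proof}

\section{The reciprocity law}\label{sec:reciprocity}

Fix an integral ideal $\ff\neq(0),(1)$, and let $\alpha:\Gal(\overline\Q/K)\to\Cl_\ff$ be the Artin homomorphism, which sends a Frobenius element at $\fp$ to the class of $\fp$. We will prove the following form of Theorem \ref{main}.

\begin{theorem}\label{ray}
Each $\xi(\fc)$ is a unit lying in an abelian extension of $K$, and
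$$\sigma(\xi(\fc))=\pm\xi(\fc\,\alpha(\sigma))\qquad\text{for all }\sigma\in\Gal(\overline\Q/K).$$
\end{theorem}

Let $\eta=\eta_\ff$. Put $\epsilon=\eta$ if $\eta>0$, and $\epsilon=\eta^2$ if $\eta<0$. Choose an integral ideal $\fa$ in each class $\fc$, and write $L=\ff\fa^{-1}$. We set
$$u(\fc)=|E_{L,\epsilon}(1)|^2=\epsilon^{2\lambda(1+L)}.$$
By \eqref{xi}, this is $\xi(\fc)^2$ if $\eta>0$ and $\xi(\fc)^4$ if $\eta<0$. By Lemma \ref{sym}(1) and Theorem \ref{periodic}(1), both $u(\fc)$ and $\xi(\fc)$ are algebraic units.

\subsection{The congruence}

Call an odd prime $p$ \emph{good} if it splits in $K$, say $(p)=\fp\fp'$, and does not divide the norm of $\epsilon^2-1$. Then $p$ is prime to $\ff$.

\begin{lemma}\label{kronecker}
Let $p$ be good, let $\fP$ lie above $p$, and let $\fc\in\Cl_\ff$. There is $\fq\in\{\fp,\fp'\}$ with the following properties.
\begin{enumerate}
\item We have $u(\fc\fq)\equiv u(\fc)^p\pmod\fP$.
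\item If $\eta>0$, or if $\eta$ has even order modulo $\fq$, then
$$\xi(\fc\fq)\equiv\nu\,\xi(\fc)^p\pmod\fP,$$
where $\nu$ is a root of unity which depends on $\fc$ and $\fq$ but not on $\fP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\epsilon'=\epsilon^{-1}$, the unit $\epsilon$ has the same order $k$ modulo $\fp$ and modulo $\fp'$. Let $E=E_{L,\epsilon^k}$. The $p$-torsion of its group is
$$p^{-1}L/L=\fp^{-1}L/L\oplus\fp'^{-1}L/L.$$
The periods of $E$ modulo $\fP$ which lie in this plane form a non-zero subspace, by Theorem \ref{periodic}(2). This subspace is stable under $\epsilon$, by Lemma \ref{sym}(2). As $p$ is good, $\epsilon$ has distinct eigenvalues on the two summands. So one of them, $\fq^{-1}L/L$, consists of periods.

The coset $1+\fq^{-1}L$ is the one attached to the ideal $\fa\fq$ in \eqref{xi}. It is the disjoint union of the $p$ cosets $1+y+L$ with $y\in\fq^{-1}L/L$. Let $\theta=\epsilon$ in case (1) and $\theta=\eta$ in case (2), and let $j$ be the order of $\theta$ modulo $\fq$. In both cases $\theta^j=\epsilon^k$. Multiplication by $\theta$ fixes $1+L$ and permutes the other cosets in $(p-1)/j$ orbits of size $j$. By \eqref{lambda}, the function $\lambda$ is constant on each orbit, and $|\theta|^{j\lambda(1+y+L)}=|E(1+y)|$ for every $y$. Additivity of $\lambda$ now gives
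\begin{equation}\label{distribution}
|\theta|^{\lambda(1+\fq^{-1}L)}=|\theta|^{p\lambda(1+L)}\prod_y\frac{|E(1+y)|}{|E(1)|},
\end{equation}
where $y$ runs over a fixed set of representatives of the non-zero orbits.

For (1), square \eqref{distribution}. Since $|E(x)|^2=E(x)/E(-x)$, each factor in the product becomes congruent to $1$. For (2), Lemma \ref{sym}(1) shows that the product in \eqref{distribution} equals $\nu\prod_yE(1+y)/E(1)$ for a root of unity $\nu$. This identity does not involve $\fP$, and the last product is congruent to $1$.
\end{proof}

\subsection{The Galois action}

Lemma \ref{kronecker} does not say which of the two primes occurs. We resolve this by using complex conjugation, which we denote by $c$.

Let $t$ be an automorphism of $\overline\Q$ which is non-trivial on $K$, and put $\alpha'(\sigma)=\alpha(t^{-1}\sigma t)$. This homomorphism sends a Frobenius element at $\fp$ to the class of $\fp'$. Since $t^{-1}ct$ is a complex conjugation at $\infty_2$, we have
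$$\alpha(c)=1,\qquad\alpha'(c)=\fr.$$

\begin{lemma}\label{action}
We have $\sigma(u(\fc))=u(\fc\,\alpha(\sigma))$ for all $\fc\in\Cl_\ff$ and $\sigma\in\Gal(\overline\Q/K)$.
\end{lemma}

\begin{proof}
Choose a finite Galois extension of $K$ which contains all the $u(\fc)$ and through which $\alpha$ and $\alpha'$ factor. By the Chebotarev density theorem, $\sigma$ acts on it as the Frobenius element of a prime $\fP$ above $p$, for infinitely many good $p$. For these primes $\sigma(u(\fc))\equiv u(\fc)^p$. A non-zero algebraic integer is divisible by primes above only finitely many $p$. So Lemma \ref{kronecker}(1) gives
$$\sigma(u(\fc))\in\{u(\fc\,\alpha(\sigma)),\ u(\fc\,\alpha'(\sigma))\}.$$
Apply the same statement to $\sigma c$. As $u(\fc)$ is real, \eqref{inverse} gives
$$\sigma(u(\fc))\in\{u(\fc\,\alpha(\sigma)),\ u(\fc\,\alpha'(\sigma))^{-1}\}.$$
If $\sigma(u(\fc))\neq u(\fc\,\alpha(\sigma))$, then $\sigma(u(\fc))$ is a positive number equal to its own inverse, and so $u(\fc)=1$. Thus the lemma holds for every class $\fc$ with $u(\fc)\neq1$. If there is one such class, then every class has this property, because $\alpha$ is surjective. If there is none, the lemma is trivial.
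\end{proof}

\subsection{Square roots}

\begin{proof}[Proof of Theorem \ref{ray}]
If all $u(\fc)$ equal $1$, then so do all $\xi(\fc)$. So we may assume that none of them equals $1$. By Lemma \ref{action},
\begin{equation}\label{fourth}
\sigma(\xi(\fc))/\xi(\fc\,\alpha(\sigma))\in\{\pm1,\pm i\}.
\end{equation}
Let $N$ be generated over $K$ by all the $\xi(\fc)$, by $i$ and $\sqrt\eta$, and by the fixed fields of $\ker\alpha$ and $\ker\alpha'$. By \eqref{fourth} this is a finite Galois extension. We must show that $\Sigma=\Gal(N/K)$ is abelian.

By Lemma \ref{action}, the condition $u(\fc\mathfrak b)=u(\fc)$ on a class $\mathfrak b$ does not depend on $\fc$, and it defines a subgroup of $\Cl_\ff$. Hence
$$\Sigma_1=\{\sigma\in\Sigma:\ u(\fc\,\alpha(\sigma))=u(\fc\,\alpha'(\sigma))\}$$
is a subgroup which does not depend on $\fc$. It is proper, since it does not contain $c$. If $\eta<0$, let $\Sigma_2$ be the proper subgroup fixing $\sqrt\eta$. If $\eta>0$, let $\Sigma_2$ be trivial.

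We claim that every $\sigma\notin\Sigma_1\cup\Sigma_2$ is central. Choose a good prime $p$, unramified in $N$, and a prime $\fp$ above it whose Frobenius class contains $\sigma$. Take $p$ so large that distinct values of $u$ stay distinct modulo every prime above $p$. Any conjugate $\sigma_1$ of $\sigma$ is the Frobenius element of some $\fP$ above $\fp$. For each $\fc$ we then have
$$u(\fc)^p\equiv\sigma_1(u(\fc))=u(\fc\fp)\not\equiv u(\fc\fp')\pmod\fP.$$
So the prime $\fq$ of Lemma \ref{kronecker} is $\fp$. If $\eta<0$, then $\eta$ is not a square modulo $\fp$, and so it has even order. Thus Lemma \ref{kronecker}(2) applies, and it gives
$$\nu\cdot\sigma_1(\xi(\fc))/\xi(\fc\fp)\equiv1\pmod\fP.$$
The left side is a root of unity, so its order is a power of $p$. By \eqref{fourth}, the ratio $\sigma_1(\xi(\fc))/\xi(\fc\fp)$ is therefore the inverse of the prime-to-$p$ part of $\nu$. It does not depend on $\sigma_1$. The remaining generators of $N$ lie in abelian extensions of $K$, so $\sigma_1=\sigma$. This proves the claim.

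Since $|\Sigma_1\cap\Sigma_2|\geq|\Sigma_1||\Sigma_2|/|\Sigma|$, the complement of $\Sigma_1\cup\Sigma_2$ has at least
$$|\Sigma|\Bigl(1-\frac{|\Sigma_1|}{|\Sigma|}\Bigr)\Bigl(1-\frac{|\Sigma_2|}{|\Sigma|}\Bigr)\geq\frac{|\Sigma|}4$$
elements. The identity is central as well, so the center of $\Sigma$ has index less than $4$. The quotient by the center is then cyclic, and $\Sigma$ is abelian. In particular $c$ is central, so all conjugates of $\xi(\fc)$ over $K$ are real. The ratio in \eqref{fourth} is therefore $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\ff$ whose prime divisors are exactly the elements of $S$, and which is divisible by the finite part of the conductor of $H/K$. Since $H\subset\R$, the group $\Gal(H/K)$ is a quotient of $\Cl_\ff$. We have
$$\exp(-\zeta_S'(0,\sigma))=\prod_{\fc\mapsto\sigma}\xi(\fc).$$
By Theorem \ref{ray}, these numbers are units in an abelian extension of $K$. The group $\Gal(\overline\Q/K)$ permutes their squares through its quotient $\Gal(H/K)$, acting by translation on $\sigma$. All three assertions follow.
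\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The maximal abelian extension}

\begin{corollary}\label{hilbert}
The maximal abelian extension $K^{\mathrm{ab}}$ of $K$ is generated over $K$ by the values of the functions $E_{L,\epsilon}$. It is enough to use fractional ideals $L$.
\end{corollary}

\begin{proof}
Let $x\neq0$, and choose a fractional ideal contained in $L$. Then $x+L$ is a finite union of cosets of this ideal, and $\epsilon$ permutes them. Each of them has the form $C=\beta(1+\ff\fa^{-1})$, with $\fa$ and $\ff\neq(1)$ coprime and integral. If the orbit of $C$ has size $k$, then $\epsilon^k$ is a power of $\eta_\ff$, and the orbit contributes the factor $\epsilon^{k\lambda(C)}$ to $|E_{L,\epsilon}(x)|$. By \eqref{lambda} and \eqref{xi}, we conclude that $|E_{L,\epsilon}(x)|$ is a product of integer powers of numbers $\xi(\fc)$. Theorem \ref{ray} and Lemma \ref{sym}(1) now give $E_{L,\epsilon}(x)\in K^{\mathrm{ab}}$. The same is clearly true of $E_{L,\epsilon}(0)=\sqrt\epsilon$.

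Conversely, suppose that $\sigma\in\Gal(K^{\mathrm{ab}}/K)$ fixes all the values for fractional ideals. Then it fixes all the $u(\fc)$, so $\xi(\fc\,\alpha(\sigma))=\xi(\fc)$ for every $\ff$ and $\fc$. Let $\chi$ be a character of $\Gal(K^{\mathrm{ab}}/K)$ with $\chi(c)=1$ which is ramified at $\infty_2$. Its conductor is $\ff\infty_2$ with $\ff\neq(1)$, and
$$-\sum_{\fc\in\Cl_\ff}\chi(\fc)\log\xi(\fc)=L'(0,\chi)\neq0.$$
Hence $\chi(\sigma)=1$. Such characters generate the group of all characters trivial on $c$, so $\sigma\in\{1,c\}$. When $n$ has an odd prime factor, the function $a$ takes a non-real value, and by \eqref{reflection} so does $E$. Thus $\sigma=1$.
\end{proof}

\subsection{Subfactors}

Izumi's construction gives a unitary category and a subfactor when $b(0)=-1/d$ with $d>0$, and $\overline{b(x)}=a(x)b(-x)$ for all $x$ \cite[\S5]{Izu01}, \cite{EG}. The subfactor has index $1+d$. Its principal graph is the star $2^n1$, which has $n$ arms of length two and one arm of length one.

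\begin{corollary}
Let $t$ be any automorphism of $\overline\Q$ which is non-trivial on $K$. Then the conjugate of $\cC_{L,\epsilon}$ by $t$ is unitary, and it is an even part of a subfactor of index $\epsilon$ with principal graph $2^n1$. Every finite abelian group generated by two elements is the group of invertible objects of such a category.
\end{corollary}

\begin{proof}
By Theorem \ref{ray} and \eqref{inverse}, the automorphism $t^{-1}ct$ inverts every $\xi(\fc)^2$. By the first paragraph of the previous proof, it also inverts $|E(x)|^2=a(x)E(x)^2$ for $x\neq0$. This says that $|t(E(x))|=1$.

Put $b=t(E/\sqrt n)$. Since $\sqrt n=\sqrt\epsilon-1/\sqrt\epsilon$ and $t(\epsilon)=\epsilon^{-1}$, we have $b(0)=-1/(\epsilon-1)$. For $x\neq0$, equation \eqref{reflection} gives $\overline{b(x)}=t(a(x))b(-x)$. So Izumi's conditions hold with $d=\epsilon-1$.

Finally, $\Z/r\Z\times\Z/rs\Z$ is the cokernel of $\gamma-1$ for the hyperbolic matrix
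$$\gamma=\begin{pmatrix}1+r^2s&rs\\ r&1\end{pmatrix}\in SL_2(\Z).$$
So this group is $(\epsilon-1)^{-1}L/L$ for a lattice $L$ in the field generated by the larger eigenvalue $\epsilon$ of $\gamma$.
\end{proof}

\end{document}
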